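\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\carn}{\hfill\rule{0.25cm}{0.25cm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}

\begin{document}
\title{Local equilibrium at shocks and contact discontinuities for
$k$-step exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the local law of the totally asymmetric $k$-step
exclusion process on the discontinuities of the Riemann problem.
For every $k$ and all densities in $(0,1)$, at shocks and at
contact discontinuities alike, it converges to the fair mixture of
two Bernoulli measures, with a Gaussian crossover on the scale
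$\sqrt t$. The proof also covers the finite range asymmetric
exclusion process. We deduce a central limit theorem for a second
class particle.
\end{abstract}

\section{Introduction and Notation}

The $k$-step exclusion process of Guiol (1999) is one of the
simplest attractive systems whose flux has an inflection point.
Guiol, Ravishankar \& Saada (1999) showed that its Riemann problem
produces contact discontinuities as well as shocks, and proved
conservation of local equilibrium away from these discontinuities.
Here we study the process on them.

Let $k\geq1$, ${\bf X}=\{0,1\}^{\Z}$, and let $p$ be a finitely
supported probability on $\Z\setminus\{0\}$. Each site $x$ carries
a Poisson clock of rate one. Each ring is marked with an
independent path $(x_0=x,x_1,\dots,x_k)$ of the random walk with
step law $p$. If $x$ is occupied when its clock rings, the particle
moves to the first empty site that the path visits before returning
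to $x$. If there is no such site it stays at $x$. This defines the
process $(\eta_t)_{t\ge0}$, with generator ${\cal L}_k$ and
semigroup $S_k(t)$. We fix $R$ such that a ring at $x$ involves
only the sites of $[x-R,x+R]$. Processes are always coupled by
using the same marked clocks. This coupling preserves the order of
configurations, so the process is {\sl attractive}.

Let $\nu_u$ be the Bernoulli product measure of density $u$, and
$\chi(u)=u(1-u)$. We assume:

\smallskip
(A1) for each $z\neq0$ there is $i\geq1$ with
$p^{*i}(z)+p^{*i}(-z)>0$;

(A2) the measures $\nu_u$, $0\le u\le1$, are invariant.

\smallskip\noindent
Both hold in the {\sl totally asymmetric case} $p(1)=1$. This and
other examples are checked in Section 4.

The {\sl height function} $N$ is defined by $N(0,0)=0$,
$N(x-1,t)-N(x,t)=\eta_t(x)$, and the rule that $N(x,t)-N(x,0)$ is
the net number of particles that have crossed the bond $(x,x+1)$ to
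the right by time $t$. We interpolate it linearly in $x$. Let
$j(\eta)$ be the net rate of crossings of $(0,1)$. The flux
$G(u)=\nu_u(j)$ is a polynomial, and we put $H=G'$. In the totally
asymmetric case $G$ equals
\[
G_k(u)=\sum_{i=1}^k iu^i(1-u)=u+\dots+u^k-ku^{k+1}.
\]

Let $\mu_{\lambda,\rho}$ be the product measure with density
$\lambda$ on $x\le0$ and $\rho$ on $x>0$, and let $\mu\tau_x$ be
the law of $\eta(x+\cdot)$ under $\mu$. For the totally asymmetric
process,
\begin{equation}\label{known}
\lim_{t\to\infty}\mu_{\lambda,\rho}\tau_{[vt]}S_k(t)=\nu_{u(v)}
\quad\mbox{at every continuity point $v$ of $u$,}
\end{equation}
where $u$ is the entropy solution at time one. This is the theorem
of Guiol, Ravishankar \& Saada (1999) for $k=2$ and
$\lambda,\rho\ne1/6$, and of Bahadoran, Guiol, Ravishankar \& Saada
(2002) in general. The hydrodynamic limit was later extended to
very general attractive systems, and to almost sure convergence
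(Bahadoran et al.\ (2006, 2010)). These laws of large numbers do not
give the limit at a discontinuity. Concerning the discontinuity
itself, Guiol, Ravishankar \& Saada (2003) showed that the rightmost
particle locates the decreasing shock when $\rho=0$. See also
Rezakhanlou (1995) for laws of large numbers for second class
particles in other attractive systems.

A fair mixture at a shock was found by Wick (1985) for a zero-range
process. For nearest neighbor simple exclusion it was obtained in
particular cases by Andjel, Bramson \& Liggett (1988), who settled
a conjecture of Liggett (1975), and by De Masi, Kipnis, Presutti \&
Saada (1989). Ferrari \& Fontes (1994) treated all densities and
found the Gaussian crossover. In these models the jumps are nearest
neighbor and the flux is concave, so there is no contact
discontinuity.

In Section 2 we prove the corresponding result for every $k$ and for
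both kinds of discontinuity. The main point is to show that the
height function is the maximum (or minimum) of two stationary height
functions up to an error $t^{4/9+\varepsilon}$, which is negligible
on the scale $\sqrt t$. Section 3 treats the second class particle,
and Section 4 other jump kernels.

\section{The hydrodynamic equation at a discontinuity}

\subsection{Heuristic derivation of the limit}

The entropy solution of $\partial_tu+\partial_xG(u)=0$ with Riemann
data $(\lambda,\rho)$ has the form $u(x/t)$. The value $u(v)$
maximizes $w\mapsto G(w)-vw$ on $[\rho,\lambda]$ if $\lambda>\rho$,
and minimizes it on $[\lambda,\rho]$ if $\lambda<\rho$ (see
Bahadoran et al.\ (2002)). Thus $s$ is a discontinuity when the
extremum for $v=s$ is attained more than once. The states
$u^-=u(s-0)$ and $u^+=u(s+0)$ are then the extremal points closest
to $\lambda$ and to $\rho$ respectively.

Initial fluctuations travel along characteristics. Those that have
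reached the discontinuity by time $t$ come from two intervals of
lengths $|H(u^\pm)-s|t$. They carry independent excess masses of
variances $\chi(u^\pm)|H(u^\pm)-s|t$. If this mass is absorbed only
by a displacement of the jump, the displacement has variance $Dt$,
where
\begin{equation}\label{D}
D=\frac{\chi(u^-)|H(u^-)-s|+\chi(u^+)|H(u^+)-s|}{(u^--u^+)^2}.
\end{equation}
What has to be proved is that no mass of order $\sqrt t$ is stored
around the jump. This is most delicate at a contact discontinuity.
There $H(u^-)=s$ or $H(u^+)=s$, so on one side the characteristics
do not bring stray mass back.

\subsection{The limit in the Riemann case}

\subsubsection{Notation and results}

Let $\Phi$ be the standard normal distribution function. For
$k\ge2$ let $c_k\in(0,1)$ be the maximizer of $G_k(u)/u$; for
instance $c_2=1/4$.

\begin{theorem}\label{main}
Consider the totally asymmetric $k$-step exclusion process, $k\ge1$,
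and let $\lambda,\rho\in[0,1]$. Exclude the data
\begin{equation}\label{exc}
(\lambda,\rho)=(0,1)\qquad\mbox{and, if $k\geq2$,}\qquad
\rho=0,\ \lambda\ge c_k .
\end{equation}
Then for every $v\in\R$,
\begin{equation}\label{half}
\lim_{t\to\infty}\mu_{\lambda,\rho}\tau_{[vt]}S_k(t)
=\tfrac12\nu_{u(v-0)}+\tfrac12\nu_{u(v+0)}.
\end{equation}
If $s$ is a shock or a contact discontinuity, then $D>0$ and for
every $y\in\R$,
\begin{equation}\label{cross}
\lim_{t\to\infty}\mu_{\lambda,\rho}\tau_{[st+y\sqrt t]}S_k(t)
=\bigl(1-\Phi(y/\sqrt D)\bigr)\nu_{u^-}+\Phi(y/\sqrt D)\,\nu_{u^+}.
\end{equation}
For the data (\ref{exc}) one has $D=0$, and
\begin{equation}\label{rigid}
\lim_{t\to\infty}\mu_{\lambda,\rho}\tau_{[st\pm t^\gamma]}S_k(t)
=\nu_{u^\pm}\qquad\mbox{for }4/9<\gamma\le1/2 .
\end{equation}
\end{theorem}

We shall deduce this from a pathwise statement for general kernels.

\begin{definition}
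A discontinuity $s$ is regular if the extremum defining $u(s)$ is
attained only at $u^-$ and $u^+$, and if each $w\in\{u^-,u^+\}$
satisfies $H(w)\neq s$ or $G''(w)\neq0$.
\end{definition}

Take independent uniform variables $U_x$ on $[0,1]$. Let $\eta^u$ be
the stationary process started from $\eta_0^u(x)=1_{\{U_x\le u\}}$,
and $N^u$ its height function. Let $\eta=\eta^{\lambda,\rho}$ start
from $\eta_0^\lambda$ on $x\le0$ and $\eta^\rho_0$ on $x>0$. From
now on $N$ is the height function of this process. An event
depending on a large real parameter $n$ holds {\sl with overwhelming
probability} (w.o.p.) if its complement has probability $O(n^{-q})$
for every $q$.

\begin{theorem}\label{general}
Assume (A1) and (A2), let $\lambda,\rho\in[0,1]$, and let $s$ be a
regular discontinuity. There is a process $(X_t)$ such that:

(i) $(X_{nt}-snt)/\sqrt n$, $0\le t\le1$, converges in law to a
Brownian motion of variance $Dt$.

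(ii) For every $\varepsilon>0$, w.o.p., all but
$n^{4/9+\varepsilon}$ of the sites $x$ with $|x-sn|\le n^{2/3}$
satisfy
\[
\eta_n(x)=\left\{\begin{array}{ll}
\eta_n^{u^-}(x),& x\le X_n;\\ \eta_n^{u^+}(x),& x>X_n.
\end{array}\right.
\]

(iii) Moreover (\ref{cross}) holds if $D>0$, and (\ref{rigid}) holds
if $D=0$.
\end{theorem}

\begin{remark}
{\rm For $(\lambda,\rho)=(0,1)$ the totally asymmetric process is
frozen, and (\ref{half}) is false at $v=0$. The only limit along a
ray that we do not determine for this process is the one with
$\rho=0$, $\lambda\ge c_k$ and $v=s$. There no initial fluctuation
reaches the front, and we expect the answer to depend on fluctuations
of order $t^{1/3}$, which our method does not resolve.}
\end{remark}

\subsubsection{Three lemmas}

The constants $c,C>0$ may change from line to line. Put
\[
\ell_u(x,t)=G(u)t-ux,\qquad \bar N^u=N^u-\ell_u,\qquad
e(u,T)=\chi(u)^{1/2}T^{3/8}+T^{1/8}.
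\]
We use three standard consequences of Poisson and Hoeffding bounds.
Each holds w.o.p.

\smallskip
(F1) No clock in $[-n^3,n^3]$ rings more than $\log^2n$ times in a
unit subinterval of $[0,n]$. So height functions vary there by
$O(\log^2n)$ in unit time.

(F2) Given $u$, $t$ and a local function $f$, every interval
$I\subset[-n^3,n^3]$ satisfies
$|\sum_{x\in I}(\tau_xf(\eta^u_t)-\nu_u(f))|\le|I|^{1/2}\log n$.

(F3) A marker that makes bounded jumps, and only at rings within a
bounded distance of it, has moved by at most $C(t+\log^2n)$ at each
time $t\le n$.

\smallskip
The first lemma says that stationary fluctuations follow
characteristics. The block decomposition in its proof is that of the
second order Boltzmann--Gibbs principle of Gon\c calves \& Jara
(2014) and Gon\c calves, Jara \& Simon (2017).

\begin{lemma}\label{transport}
For each $q\geq2$ there is $C_q$ such that for all $u\in[0,1]$,
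$x\in\R$, $T\ge1$ and $0\le t\le T$,
\[
\|\bar N^u(x+H(u)t,t)-\bar N^u(x,0)\|_q\le C_q\,e(u,T).
\]
\end{lemma}

\noindent{\bf Proof:} Write $e=e(u,T)$, $\chi=\chi(u)$,
$\bar f=f-\nu_u(f)$ and $\bar\eta=\eta^u-u$. A local function $f$ is
constant off an event of $\nu_u$-probability $O(\chi)$. Splitting
into finitely many sums of independent terms, we get from
Rosenthal's inequality
\begin{equation}\label{ros}
\Bigl\|\sum_y c_y\tau_y\bar f\Bigr\|_q\le
C\Bigl[\Bigl(\chi\sum_yc_y^2\Bigr)^{1/2}+\max_y|c_y|\Bigr].
\end{equation}

Let $L=\lceil T^{3/4}\rceil$ and $m=\lceil T^{1/2}\rceil$. The
weights $\varphi_t(y)=L^{-1}(1-|y-x-H(u)t|/L)_+$ sum to one over
$y\in\Z$. Put $Y_t=\sum_y\varphi_t(y)\bar N^u(y,t)$. By (\ref{ros}),
\[
\|Y_t-\bar N^u(x+H(u)t,t)\|_q\le C(\sqrt{\chi L}+1)\le Ce,
\]
so it suffices to bound $Y_t-Y_0$. Summation by parts in the term
containing $\partial_t\varphi_t$ gives
\[
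Y_t-Y_0=M_t+\int_0^t\sum_y\varphi_\sigma(y)
\bigl[\tau_y\bar j-H(u)\bar\eta(y)\bigr]d\sigma
+\int_0^t\sum_yc_\sigma(y)\bar\eta(y)\,d\sigma .
\]
Here configurations are taken at time $\sigma$, and $c_\sigma$ is
$O(L^{-2})$ and supported on $O(L)$ sites. By (\ref{ros}) the last
term has norm at most $CTL^{-3/2}\le C$. The martingale $M$ has
jumps $O(1/L)$ at total rate $O(L)$, so
$\|M_t\|_q\le C\sqrt{T/L}\le Ce$.

The function $j$ is a linear combination of monomials
$\pi_I=\prod_{i\in I}\eta(i)$. If $i=\max I$ and
$I'=I\setminus\{i\}$, then
\[
\bar\pi_I=u\bar\pi_{I'}+u^{|I'|}\bar\eta(i)+\bar\pi_{I'}\bar\eta(i).
\]
By induction, $\bar j-H(u)\bar\eta(0)$ is a linear combination, with
bounded coefficients, of differences $\bar\eta(i)-\bar\eta(0)$ and
of products $\bar\pi_{I'}\bar\eta(i)$ with $I'\subset(-\infty,i)$.
After summation by parts, the differences give terms like the one
with $c_\sigma$. Up to a translation of $\varphi$, it remains to
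bound the time integral of $\sum_y\varphi_\sigma(y)f_y\bar\eta(y)$,
where $f_y=\tau_yf$ and $f$ is a centered monomial in the negative
sites.

Replace $\bar\eta(y)$ by its average over $[y,y+m)$ and telescope the
difference. The sum becomes $U_\sigma+V_\sigma$, where
\begin{align*}
U_\sigma&=\frac1m\sum_yw_y'\bar\eta(y),&
w'_y&=\sum_{i=0}^{m-1}\varphi_\sigma(y-i)f_{y-i},\\
V_\sigma&=\sum_yw_y(\bar\eta(y)-\bar\eta(y+1)),&
w_y&=\sum_{i=0}^{m-1}\frac{m-1-i}{m}\varphi_\sigma(y-i)f_{y-i}.
\end{align*}
Both $w_y$ and $w_y'$ depend only on sites to the left of $y$, and
vanish except for $O(L)$ values of $y$. By (\ref{ros}) their norms
of any fixed order are at most $C(\sqrt{\chi m}+1)/L\le CeT^{-7/8}$.
Since $U_\sigma$ is a sum of martingale differences in $y$,
Burkholder's inequality gives $\|U_\sigma\|_q\le Ce/T$, which is
enough for this term. Also $W_\sigma=\sum_yw_y^2$ satisfies
$\|W_\sigma\|_q\le Ce^2/T$.

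A particle at $y$ jumps to an empty site $y'$ at rate at least
$p(y'-y)$. By (A1), the exchange of two neighboring sites is a
product of a fixed number of exchanges along such jumps. So for local
$F$, by (A2),
\[
-\nu_u(F{\cal L}_kF)\ge c\sum_y\nu_u\bigl[(F(\eta^{y,y+1})-F(\eta))^2\bigr],
\]
where $\eta^{y,y+1}$ is $\eta$ with the two sites exchanged. This
exchange fixes $w_y$ and $\nu_u$. Hence for real $\beta$,
\begin{align*}
\beta\nu_u(V_\sigma F^2)&=\frac\beta2\sum_y\nu_u\bigl[w_y(\eta(y)-\eta(y+1))
(F(\eta)^2-F(\eta^{y,y+1})^2)\bigr]\\
&\le-\nu_u(F{\cal L}_kF)+C_0\beta^2\nu_u(W_\sigma F^2).
\end{align*}
Thus ${\cal L}_k+\beta V_\sigma-C_0\beta^2W_\sigma$ is dissipative in
$L^2(\nu_u)$. The Feynman--Kac formula (Kipnis \& Landim (1999),
Appendix 1) yields
\[
\E\exp\int_0^t(\beta V_\sigma-C_0\beta^2W_\sigma)\,d\sigma\le1 .
\]
The positive part of the exponent therefore has bounded moments.
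Taking $\beta=\pm1/e$ and using the bound on $W_\sigma$, we get
$\|\int_0^tV_\sigma d\sigma\|_q\le Ce$. \carn

\medskip
By a union bound and (F1), for each fixed $u$ we have w.o.p.
\begin{equation}\label{unif}
|\bar N^u(x,t)-\bar N^u(x-H(u)t,0)|\le n^{2/5}\qquad(|x|\le n^2,\ t\le n).
\end{equation}

The second lemma is an approximate maximum principle. It is a local,
quantitative form of the macroscopic stability of Bramson \&
Mountford (2002), and follows their idea of labeling discrepancies.
For integers $x_0$, $1\le T\le t_0\le n$, $1\le L\le n$, and for
$u\in[0,1]$, let ${\cal R}$ be the parallelogram of points
\begin{equation}\label{par}
(x,t)=(x_0-H(u)\sigma+\xi,\ t_0-\sigma),\qquad
0\le\sigma\le T,\quad|\xi|\le L.
\end{equation}
Let $\partial{\cal R}$ be the union of its bottom $\{\sigma=T\}$ and
its sides $\{|\xi|=L\}$.

\begin{lemma}\label{maxp}
Let $\Gamma$ be the difference of the height functions of two
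processes $\eta,\eta'$, coupled from time $t_0-T$ on, whose states at
that time are independent of the later clocks. Then w.o.p., uniformly
in these states and in ${\cal R}$,
\[
\Gamma(x_0,t_0)\le\sup_{\partial{\cal R}}\Gamma+\log^2n .
\]
\end{lemma}

\noindent{\bf Proof:} Call $y$ a positive or negative discrepancy if
$\eta(y)-\eta'(y)$ equals $1$ or $-1$. Compare the first empty sites
of $\eta$ and $\eta'$ along the mark of a ring at $x$. One sees that
the ring either moves at most one discrepancy inside $J_x=[x-R,x+R]$,
or annihilates two discrepancies of opposite signs in $J_x$.

We first show that if two opposite discrepancies are within distance
$2R$, then a bounded number of suitable marked rings nearby produces
an annihilation. By (A1) the two are joined by a self-avoiding path
$y_0,\dots,y_m$ of bounded length with $p(y_{i+1}-y_i)>0$. Exchanging
$\eta$ and $\eta'$ if necessary, let $y_0$ be the positive one. We
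use induction on $m$.
\begin{itemize}
\item If an interior site is a discrepancy, pass to a shorter path
with opposite ends. Otherwise $\eta=\eta'$ on the interior.
\item If $y_i$ is the first empty interior site, ring
$y_{i-1},\dots,y_0$ in turn, with first steps along the path. This
brings the positive discrepancy to $y_1$.
\item If the interior is full and $m\le k$, a ring at $y_0$ whose
mark begins with the path annihilates the pair.
\item If the interior is full and $m>k$, the ring marked
$(y_{m-k},\dots,y_m)$ moves the negative discrepancy to $y_{m-k}$.
\end{itemize}
Let $m_1$ bound the number of rings used. Choose $R'\geq 4Rm_1$ such
that all these paths have diameter less than $R'/2$.

Label the positive discrepancies, and keep the labels in their
spatial order. When a ring at $x$ causes an annihilation, remove a
label chosen uniformly among those within distance $R'$ of $x$.
Labels then jump by at most $2R'$, and only at rings within distance
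$R'$. The {\sl level} of a label at $y$ is $\Gamma(y,t)$. It changes
by a bounded amount at a ring, and only at the following
{\sl critical} rings:

(a) an annihilation within distance $R'$ of the label;

(b) any other ring at an $x$ such that $J_x$ contains the label and a
negative discrepancy.

\noindent Indeed, if $J_x$ contains the label and no negative
discrepancy, the level is $\Gamma(x+R,t)$ plus the number of labels
to its right in $J_x$, and neither term changes.

At a ring of type (a) the label is removed with probability at least
$1/(2R'+1)$. After a ring of type (b) it is at a site $y$ within
distance $2R$ of a negative discrepancy. With conditional probability
at least $c$, the next rings in $[y-2R',y+2R']$ are those constructed
above, and the resulting annihilation removes this label. So from
each critical ring on, the label has conditional probability at least
$c$ of being removed within $m_1$ further critical rings. The total
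variation of its level thus has a uniform exponential tail.

By (F3) and the ordering, w.o.p.\ only labels that start within
distance $n^2$ of $x_0$ can lie in $[x_0,x_0+L]$ at time $t_0$.
W.o.p.\ the levels of all these labels vary by less than
$\frac12\log^2n$. If $\Gamma(x_0,t_0)\le\Gamma(x_0+L,t_0)$ there is
nothing to prove. Otherwise $(x_0,x_0+L]$ contains a label at time
$t_0$, and the leftmost one has level at least $\Gamma(x_0,t_0)-1$.
Followed backwards, it either reaches the bottom of ${\cal R}$ or
comes within distance $2R'$ of a side. As $\Gamma$ is $1$-Lipschitz
in space, the lemma follows. \carn

\medskip
The third lemma says that, where $N$ lies nearly below a plane of
slope $-u$, it cannot grow much faster than $G(u)$. It plays the role
of consistency in the theory of monotone schemes (Barles \&
Souganidis (1991)). For a function $F$ on ${\cal R}$, write
$\Delta F=F(x,t)-F(x_0,t_0)$.

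\begin{lemma}\label{touch}
Fix $\delta>0$. W.o.p.\ there is no parallelogram (\ref{par}) with
$|x_0|\le n^2$ for which $h:=\sqrt{\chi(u)L}\ge n^\delta e(u,T)$ and
\[
\Delta(N-\ell_u)\le h/4\ \mbox{ on }{\cal R},\qquad
\Delta(N-\ell_u)\le-2h\ \mbox{ on the bottom of }{\cal R}.
\]
\end{lemma}

\noindent{\bf Proof:} Such a parallelogram has $\chi(u)\geq1/n$. We
may therefore round $u$ to $n^{-4}\Z$, at the price of replacing
$h/4$, $-2h$ and $n^\delta$ by $h/3$, $-3h/2$ and $n^\delta/2$. Only
polynomially many parallelograms remain. Fix one, and let ${\cal E}$
be the event that the two relaxed inequalities hold on it.

At time $t_0-T$ start a process $\eta'$ from an independent
configuration of law $\nu_u$. Let $N'$ be its height function, and put
\[
F'(\sigma,\xi)=(N'-\ell_u)(x,t)-(N-\ell_u)(x_0,t_0)
\]
in the coordinates (\ref{par}). Choose the additive constant in $N'$
so that $F'(T,0)=0$; this constant is irrelevant in Lemmas
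\ref{transport} and \ref{maxp}. Then $\xi\mapsto F'(T,\xi)$ is a
centered random walk, with steps bounded by one and of variance
$\chi(u)$. Since $h\to\infty$, the invariance principle shows that
\[
{\cal V}=\Bigl\{F'(T,-L)\ge h,\ F'(T,L)\ge h,\
\min_{|\xi|\le L}F'(T,\xi)\ge-h\Bigr\}
\]
has probability at least some $c>0$. It is independent of ${\cal E}$.

By Lemma \ref{transport} and (F1), w.o.p.
$|F'(\sigma,\xi)-F'(T,\xi)|\le h/10$ on all of ${\cal R}$. If in
addition ${\cal E}\cap{\cal V}$ occurs, then
$N-N'=\Delta(N-\ell_u)-F'$ is at most $-h/2$ on $\partial{\cal R}$
and at least $-h/10$ at $(x_0,t_0)$. Lemma \ref{maxp} excludes this
w.o.p. Hence $c\,\P({\cal E})\le\P({\cal E}\cap{\cal V})=O(n^{-q})$
for every $q$, uniformly in the parallelogram. \carn

\subsubsection{Proof of Theorem \ref{general}}

The reflection $x\mapsto1-x$ changes $p$ into $p(-\cdot)$, $G$ into
$-G$ and $s$ into $-s$, and exchanges $\lambda$ and $\rho$. It
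preserves the hypotheses, so we may assume $\lambda>\rho$. Put
\[
a=u^-,\qquad b=u^+,\qquad d=a-b>0,\qquad g(u)=G(a)-sa-G(u)+su .
\]
On $[\rho,\lambda]$ the function $g$ vanishes at $a$ and $b$ and is
positive elsewhere. In particular $H(b)\le s\le H(a)$. The main
estimate is the following.

\begin{proposition}\label{height}
For every $\varepsilon>0$, w.o.p., for all $x$ with
$|x-sn|\le2n^{2/3}$,
\[
0\le N(x,n)-\max\{N^a(x,n),N^b(x,n)\}\le n^{4/9+\varepsilon}.
\]
\end{proposition}

\noindent{\bf Proof:} Let $w\in[\rho,\lambda]$ and let $N'$ be the
height function of $\eta^{w,\rho}$. Since $\eta\ge\eta^{w,\rho}$, the
function $N-N'$ is nonincreasing in $x$, and it vanishes far to the
right. Since $\eta^{w,\rho}\le\eta^w$, the function $N'-N^w$ is
nondecreasing, and it vanishes far to the left. So $N\ge N'\ge N^w$,
which gives the lower bound.

The upper bound has three steps. We build a barrier $P$, check that
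$N<P$ near the boundary of a cone, and use Lemma \ref{touch} to show
that $N$ cannot reach $P$ inside. We work on the events in
(F1)--(F3), (\ref{unif}) and Lemma \ref{touch}. All $o(\cdot)$ terms
are uniform as $n\to\infty$. Let $\varepsilon\le1/100$ and
\[
r=n^{4/9+\varepsilon},\qquad K=n^{\varepsilon/2},\qquad
\kappa=n^{-4/9}\log n,\qquad\delta=\varepsilon/20 .
\]

\noindent{\it First step: the barrier.}\par
By (F3) there is $C_1\ge|s|+1$ such that, for $t\le n$,
\begin{equation}\label{cone}
N=N^\lambda\ \mbox{ if }x\le-C_1(t+r),\qquad
N=N^\rho\ \mbox{ if }x\ge C_1(t+r).
\end{equation}
We work in ${\cal D}=\{0\le t\le n,\ |x|\le2C_1(t+r)\}$.

For $w\in\{a,b\}$ let $\beta_w$ be the linear interpolation of
$\bar N^w(\cdot,0)$ between the multiples of $\lceil n^{8/9}\rceil$.
Then $\beta_w(0)=0$, and $\beta_w\equiv0$ if $w\in\{0,1\}$. By (F2),
on $[-n^2,n^2]$ the function $\beta_w$ is $\kappa$-Lipschitz and
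within $Cn^{4/9}\log n$ of $\bar N^w(\cdot,0)$. Put
\[
\Lambda_w(x,t)=\ell_w(x,t)+\beta_w(x-H(w)t),\qquad
z=(\Lambda_b-\Lambda_a)/d .
\]
By (\ref{unif}), and since $\ell_b-\ell_a=d(x-st)$, we have on
${\cal D}$
\begin{equation}\label{lam}
|N^w-\Lambda_w|\le r,\qquad z(x,t)=x-st+O(\kappa(t+r)).
\end{equation}

If $H(a)\ne s$ or $a=1$, then $a=\lambda$, and we put $\delta_a=0$.
Otherwise $g''(a)>0$ by regularity. We then choose $\delta_a>0$ such
that $a+\delta_a<1$, $g>0$ on $(a,a+\delta_a]$, and
\begin{equation}\label{cap}
a+\delta_a>\lambda\ \mbox{ if }\lambda<1,\qquad
12C_1(1-a-\delta_a)\le g(1)\ \mbox{ if }\lambda=1.
\end{equation}
By regularity there is $c_0>0$ such that on $[(a+b)/2,a+\delta_a]$
\begin{equation}\label{gap}
g(u)\ge c_0(u-a)^2,\qquad\mbox{and}\quad g(u)\ge c_0|u-a|\
\mbox{ if }H(a)\neq s .
\end{equation}
Define $\delta_b$ in the mirror way, with $b,\rho,0,b-\delta_b$ in
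place of $a,\lambda,1,a+\delta_a$. Take $c_0$ so that the mirror
image of (\ref{gap}) holds on $[b-\delta_b,(a+b)/2]$. The
computations below are the same on the two sides, and we give them
on the side of $a$.

Let $A\ge1/c_0$ be a constant to be fixed in the second step, and let
$B=c_0A+3$. Define
\[
\psi(z)=d\,z_+-\frac{dr}2\log\Bigl(1+\frac{|z|}r\Bigr),\qquad
f_w(\zeta,t)=\max_{0\le\alpha\le\delta_w}
\Bigl(\alpha\zeta-\frac{\alpha^2(t+r)}{2A}\Bigr),
\]
\[
P=\Lambda_a+\psi(z)+f_a(-z,t)+f_b(z,t)+Br\log(t+r).
\]
The function $\psi$ is $C^1$, with $\psi''(z)=dr/(2(r+|z|)^2)$. It
rounds off the corner of $\max(\Lambda_a,\Lambda_b)=\Lambda_a+d\,z_+$.
The terms $f_w$ account for the rarefaction fans, and
$0\le f_w(\zeta,t)\le A\zeta_+^2/(2(t+r))$. On ${\cal D}$ the
function $P$ is Lipschitz uniformly in $n$, and
\begin{equation}\label{size}
\tfrac12r\log n\le P-\max(\Lambda_a,\Lambda_b)-f_a(-z,t)-f_b(z,t)
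\le Cr\log n .
\end{equation}

\noindent{\it Second step: $N<P$ at the points of ${\cal D}$ with
$t\le r$ or $|x|\ge C_1(t+r)$.}\par
If $t\le r$, then $\Lambda_a=O(r)$. Also $N=O(r)$, by (\ref{cone}),
(\ref{unif}) and the Lipschitz property of $N$. So (\ref{size}) gives
$N<P$.

Now let $t>r$ and $x\le-C_1(t+r)$, so that $N=N^\lambda$. If
$\delta_a=0$, then $a=\lambda$, and (\ref{lam}) and (\ref{size}) give
$N<P$. Suppose $\delta_a>0$. Put $y=st-x\in[t+r,3C_1(t+r)]$. By
(\ref{unif}) and (F2),
\[
N=\ell_\lambda+o(t+r)=\ell_a+(\lambda-a)y-g(\lambda)t+o(t+r).
\]
Taking $\alpha=\delta_a$ in $f_a$, we obtain
\[
P-N\ge(a+\delta_a-\lambda)y+g(\lambda)t-\frac{t+r}{2A}-o(t+r).
\]
By (\ref{cap}) the first two terms add up to at least $c(t+r)$, with
$c$ independent of $A$. We fix $A$ so large that the right-hand side
is positive, and likewise on the side of $b$.

\medskip
\noindent{\it Third step, part 1: expansion at a point of contact.}\par
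Suppose that $N\ge P$ at some integer point $(x_0,t_0)\in{\cal D}$,
and take $t_0$ minimal. Then $t_0>r$ and $|x_0|<C_1(t_0+r)$. By the
second step, minimality and (F1),
\begin{equation}\label{before}
N\le P+C\log^2n\qquad\mbox{on }{\cal D}\cap\{t\le t_0\}.
\end{equation}
Say $z(x_0,t_0)=-\zeta\le0$. Put
\[
\theta=\psi'(-\zeta)=\frac{dr}{2(r+\zeta)},\quad
\alpha=\min\Bigl(\delta_a,\frac{A\zeta}{t_0+r}\Bigr),\quad
\omega^2=\frac r{t_0+r},\quad u=a-\theta+\alpha .
\]
Here $\alpha$ is the maximizer in $f_a(\zeta,t_0)$, and
$u\in[(a+b)/2,a+\delta_a]$. (On the other side one takes
$u=b+\theta-\alpha$.) Let
\[
\mu=\left\{\begin{array}{ll}
\theta^2+\alpha^2+\omega^2,&\mbox{if }H(a)=s;\\
\theta+\omega^2,&\mbox{if }H(a)\neq s.
\end{array}\right.
\]
Since $\zeta\le C(t_0+r)$ and $t_0\le n$, we have
\begin{equation}\label{mu}
\frac r{2n}\le\omega^2\le\mu\le C,\qquad\theta\ge c\,\omega^2,\qquad
\theta+\alpha\le C\sqrt\mu,\qquad\kappa=o(\sqrt\mu).
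\end{equation}
Moreover $2\theta\alpha\le A\omega^2$, so
$(u-a)^2\ge\theta^2+\alpha^2-A\omega^2$. By (\ref{gap}) and the
choice of $A$ and $B$,
\begin{equation}\label{margin}
g(u)-\frac{\alpha^2}{2A}+B\omega^2\ge c\mu .
\end{equation}

For integers $T,L$, put $h=\sqrt{\chi(u)L}$ and
\[
E=\sqrt\mu\,L+\mu T\ \mbox{ if }a<1,\qquad
E=\theta L+\mu T\ \mbox{ if }a=1 .
\]
In part 2 we choose $T$ and $L$ such that
\begin{equation}\label{scales}
T+L=o(t_0),\quad n^\delta e(u,T)\le h\le n^{2/5},\quad
h=o(\mu T),\quad E^2=o(rh).
\end{equation}
Assume this for now. The parallelogram (\ref{par}) then lies in
${\cal D}$, and $t+r\geq(t_0+r)/2$ on it. The increment $Z=\Delta z$
satisfies
\[
|Z|\le C\bigl(L+(|H(u)-s|+\kappa)T\bigr).
\]
This is at most $C(L+\sqrt\mu\,T)$ if $H(a)=s$, and at most $C(L+T)$
otherwise. In both cases $\theta|Z|\le CE=o(r)$, and hence
$|Z|\le(r+\zeta)/2$.

We bound the increments on ${\cal R}$ of the five terms in
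\begin{align*}
P-\ell_u={}&[\Lambda_a+(a-u)z-\ell_u]+[\psi(z)-\theta z]\\
&+[f_a(-z,t)+\alpha z]+f_b(z,t)+Br\log(t+r).
\end{align*}

The first term equals
\[
g(u)t+\frac{u-b}d\beta_a(x-H(a)t)+\frac{a-u}d\beta_b(x-H(b)t).
\]
The argument of $\beta_w$ changes by $\xi-(H(u)-H(w))\sigma$. If
$a<1$, then $\chi(u)\ge c$. If $a=1$, then $\beta_a\equiv0$ and
$|a-u|=\theta\le2\chi(u)$. In both cases the increment is at most
\[
-g(u)\sigma+C\kappa\bigl(|u-a|\sigma+\chi(u)L\bigr)
=-g(u)\sigma+o(\mu)\sigma+o(h).
\]

Since $|Z|\le(r+\zeta)/2$, Taylor's formula bounds the increment of
the second term by $C\theta^2Z^2/r\le CE^2/r$.

The third term vanishes if $\delta_a=0$. Otherwise $H(a)=s$ and
$a<1$. For $0\le\alpha'\le\delta_a$, optimality of $\alpha$ gives
$(\alpha'-\alpha)(\zeta-\alpha(t_0+r)/A)\le0$. So the increment is at
most
\[
\frac{\alpha^2\sigma}{2A}+\max_{\alpha'}\Bigl[(\alpha'-\alpha)
\Bigl(\frac{\alpha\sigma}A-Z\Bigr)
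-\frac{(\alpha'-\alpha)^2(t+r)}{2A}\Bigr]
\le\frac{\alpha^2\sigma}{2A}+C\frac{(L+\sqrt\mu\,T)^2}{t_0+r}.
\]
As $1/(t_0+r)\le\mu/r$, the last term is at most $CE^2/r$.

The fourth term vanishes at $(x_0,t_0)$. It can be positive only
where $Z>\zeta$, which forces $\zeta<r$ and $\theta>d/4$. It is then
at most $AZ^2/(2r)\le CE^2/r$.

By concavity, the increment of the fifth term is at most
$-B\omega^2\sigma$.

Add these bounds, and use (\ref{margin}), (\ref{scales}),
(\ref{before}) and $N(x_0,t_0)\ge P(x_0,t_0)$. We get
\[
\Delta(N-\ell_u)\le\Delta(P-\ell_u)+C\log^2n\le-c\mu\sigma+o(h)
\qquad\mbox{on }{\cal R}.
\]
Since $h=o(\mu T)$, this contradicts Lemma \ref{touch}.

\medskip
\noindent{\it Third step, part 2: choice of the scales.}\par
{\bf Case 1:} $a<1$. Take $T=\lceil K\mu^{-8/5}\rceil$ and
$L=\lceil K\mu^{-6/5}\rceil$. As $\chi(u)\ge c$, the order of $h$ is
$K^{1/2}\mu^{-3/5}$. Therefore
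\[
h\le CK^{1/2}n^{1/3}\le n^{2/5},\qquad
\frac h{e(u,T)}\ge cK^{1/8}\ge n^\delta,\qquad
\frac h{\mu T}\le CK^{-1/2}.
\]
The exponent $4/9$ is used in the next inequality: by (\ref{mu}),
\[
r\mu^{4/5}\ge c\,r^{9/5}n^{-4/5}=c\,n^{9\varepsilon/5},
\qquad\mbox{so}\qquad K^2=o(r\mu^{4/5}).
\]
It gives $T+L\le CK^2\mu^{-9/5}=o(r/\mu)$, and
$r/\mu\le t_0+r\le2t_0$. Finally $E\le CK\mu^{-7/10}$, whence
$E^2=o(r\mu^{-3/5})=o(rh)$.

{\bf Case 2:} $a=1$. Now $\theta/2\le\chi(u)\le\theta$. Take
$T=\lceil Kn^{1/8}/\mu\rceil$ and $L=\lceil n^{1/4}/\chi(u)\rceil$.
Then $h$ is of order $n^{1/8}$, and $h=o(\mu T)$. By (\ref{mu}),
$T+L\le Cn^{1/4}/\omega^2=o(t_0)$. Next, $E^2\le Cn^{1/2}=o(rh)$.
Since $\chi(u)^{1/2}\le C\mu^{1/4}$ and $\mu\ge cn^{-5/9}$,
\[
e(u,T)\le C(Kn^{1/8})^{3/8}\mu^{-1/8}\le CK^{3/8}n^{1/8-5/576}
\le n^{-\delta}h .
\]
Thus (\ref{scales}) holds in both cases.

\medskip
\noindent{\it Third step, conclusion.}\par
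We have shown that $N<P$ at all integer points of ${\cal D}$. So
$N(x,n)\le P(x,n)+C\log^2n$ for $|x-sn|\le2n^{2/3}$. At these points
$|z|\le Cn^{2/3}$ by (\ref{lam}), so $f_a+f_b\le Cn^{1/3}$. Now
(\ref{size}) and (\ref{lam}) give $N\le\max(N^a,N^b)+Cr\log n$. As
$\varepsilon$ is arbitrary, the proposition follows. \carn

\medskip
\noindent{\bf Proof of (i).} The function $N^a-N^b$ is nonincreasing
in $x$. Let $X_t$ be the largest integer at which it is nonnegative
at time $t$. Put
\[
\Xi_t=\bar N^a((s-H(a))t,0)-\bar N^b((s-H(b))t,0).
\]
By (\ref{unif}) and (F2), w.o.p., for all $t\le n$ and
$|y|\le n^{2/3}$,
\[
(N^a-N^b)(st+y,t)=-dy+\Xi_t+O(n^{2/5}),\qquad|\Xi_t|\le C\sqrt n\log n .
\]
Consequently, w.o.p.,
\begin{equation}\label{X}
\sup_{t\le n}|X_t-st-\Xi_t/d|\le Cn^{2/5}.
\end{equation}
Since $H(b)\le s\le H(a)$, the two random walks in $\Xi$ use the
sites $x\le0$ and $x>0$ respectively, so they are independent.
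Donsker's theorem gives (i), with $D$ as in (\ref{D}).

\medskip
\noindent{\bf Proof of (ii).} The data $(\lambda,\rho)$, $(a,\rho)$
and $(a,b)$ all have the regular discontinuity $s$, with states $a$
and $b$. So Proposition \ref{height} applies to all three. We have
\[
\eta^{\lambda,\rho}\ge\eta^{a,\rho},\qquad
\eta^{a,\rho}\le\eta^{a,b},\qquad\eta^b\le\eta^{a,b}\le\eta^a .
\]
For two ordered configurations, the number of discrepancies in an
interval is the variation of the difference of their heights between
its endpoints. Hence, w.o.p., $\eta_n$ and $\eta_n^{a,b}$ differ at
$O(n^{4/9+\varepsilon})$ sites of the window. The same holds for
$\eta^{a,b}_n$ and $\eta_n^a$ to the left of $X_n$, where the maximum
in the proposition is $N^a$. It also holds for $\eta_n^{a,b}$ and
$\eta_n^b$ to the right of $X_n$. As $\varepsilon$ is arbitrary, (ii)
follows.

\medskip
\noindent{\bf Proof of (iii).} As in Ferrari, Fontes \& Vares (2000),
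we pass from spatial averages to single sites by monotonicity. Let
$f$ be an increasing local function, and $m_n(x)=\E\,\tau_xf(\eta_n)$.
Since $\mu_{\lambda,\rho}\tau_1\le\mu_{\lambda,\rho}$, attractiveness
shows that $m_n$ is nonincreasing.

Let $D>0$ and $y_1<y_2$. Apply (ii), then (F2) to $\eta^a_n$ and
$\eta^b_n$, then (i). We find that the average of $m_n$ over
$[sn+y_1\sqrt n,sn+y_2\sqrt n]$ converges to the average over
$[y_1,y_2]$ of the continuous function
\[
m(y)=\bigl(1-\Phi(y/\sqrt D)\bigr)\nu_a(f)+\Phi(y/\sqrt D)\,\nu_b(f).
\]
By monotonicity, $m_n(x_n)\to m(y)$ whenever $(x_n-sn)/\sqrt n\to y$.
Increasing local functions determine weak convergence, so
(\ref{cross}) holds.

If $D=0$, then $\Xi\equiv0$, and $|X_n-sn|\le Cn^{2/5}$ w.o.p.\ by
(\ref{X}). For $4/9<\gamma\le1/2$, the averages of $m_n$ over
$sn+[n^\gamma/2,n^\gamma]$ and $sn+[n^\gamma,2n^\gamma]$ then both
tend to $\nu_b(f)$. The corresponding averages on the left tend to
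$\nu_a(f)$. Monotonicity gives (\ref{rigid}). \carn

\subsubsection{Proof of Theorem \ref{main}}

\begin{lemma}\label{rolle}
If $G''$ has at most one zero in $[0,1]$, then every discontinuity
$s$ is regular, and $H(u^-)$ and $H(u^+)$ are not both equal to $s$.
\end{lemma}

\noindent{\bf Proof:} By Rolle's theorem $H-s$ has at most two zeros
in $[0,1]$, and it has one strictly between any two extremal points.
A third extremal point would lie between $u^-$ and $u^+$ and be itself
a zero, giving three zeros. The equalities $H(u^-)=H(u^+)=s$ would
also give three. If $H(w)=s$ for one of the states $w$, then $G''$
vanishes strictly between the states, so $G''(w)\ne0$. \carn

\medskip
We have $G_1''=-2$. For $k\ge2$ we have $G_k''(0)=2$, and
\[
u^{1-k}G_k''(u)=\sum_{i=2}^ki(i-1)u^{i-k-1}-k^2(k+1)
\]
is strictly decreasing on $(0,1]$. So Lemma \ref{rolle} and Theorem
\ref{general} apply.

It remains to decide when $D=0$. This means that each state $w$ lies
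in $\{0,1\}$ or satisfies $H(w)=s$. If both states lie in $\{0,1\}$,
then $s=0$, and the positivity of $G_k$ on $(0,1)$ forces
$(\lambda,\rho)=(0,1)$. Otherwise, by Lemma \ref{rolle}, one state is
$0$ or $1$ and the other is a point $w\in(0,1)$ with $H(w)=s$. Then
$w$ is a critical point of $G_k(u)/u$ or of $G_k(u)/(1-u)$. The latter
function is $\sum_{i\le k}iu^i$ and has none. The former has none for
$k=1$. For $k\ge2$ its derivative divided by $u^{k-1}$ decreases
strictly from $+\infty$ to a negative value, so its only critical
point is the maximizer $c_k$. In that case $G_k(u)-su$ is negative
except at $0$ and $c_k$. These two points are the states of a
discontinuity exactly when $\rho=0$ and $\lambda\ge c_k$.

So $D=0$ exactly for the data (\ref{exc}), and Theorem
\ref{general}(iii) gives (\ref{cross}) and (\ref{rigid}). Finally,
(\ref{half}) is (\ref{cross}) with $y=0$ at a discontinuity, and
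(\ref{known}) elsewhere. \carn

\section{Asymptotic behavior of a second class particle}

Couple two processes whose initial configurations differ at the
origin, agree elsewhere, and have law $\mu_{\lambda,\rho}$ off the
origin. At time $t$ they differ at exactly one site $Q_t$, the
position of the second class particle.

\begin{theorem}
Under the hypotheses of Theorem \ref{general}, if $D>0$, then for
every $y\in\R$,
\[
\lim_{t\to\infty}\P(Q_t\ge st+y\sqrt t)=
\frac{u^+-\rho}{\lambda-\rho}
+\frac{u^--u^+}{\lambda-\rho}\bigl(1-\Phi(y/\sqrt D)\bigr).
\]
In particular, if $u^-=\lambda$ and $u^+=\rho$, then
$(Q_t-st)/\sqrt t$ converges in law to a centered normal variable of
variance $D$.
\end{theorem}

\noindent{\bf Proof:} We use the identity of Ferrari \& Kipnis (1995).
The measures $\mu_{\lambda,\rho}$ and $\mu_{\lambda,\rho}\tau_1$
differ only in the density at the origin. Therefore
\[
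\E\eta_t(x)-\E\eta_t(x+1)=(\lambda-\rho)\P(Q_t=x).
\]
Summing gives $\E\eta_t(x)=\rho+(\lambda-\rho)\P(Q_t\ge x)$, and
(\ref{cross}) concludes the proof. \carn

\section{Generalizations}

\noindent 1. Suppose that $k\le2$, or that $p$ is carried by the
positive integers. We check (A2). It suffices to show that on a large
torus each configuration is entered and left at the same total rate.
By reversal of paths, the entrance rate for $p$ is the exit rate for
$p(-\cdot)$. The exit rate is the number of particles minus the total
weight of the marks that start at a particle and leave it in place. In
the present cases a mark cannot return to its starting point before
its last step. So these marks are exactly the $k$-step paths inside the
occupied set, whose total weight is the same for $p$ and $p(-\cdot)$.

In both cases the jumps completed at the $i$-th step contribute
$i\bar p\,u^i(1-u)$ to the flux, where $\bar p=\sum_xxp(x)$. Thus
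$G=\bar p\,G_k$. If (A1) holds and $\bar p\ne0$, then by Lemma
\ref{rolle} Theorem \ref{general} applies to every discontinuity. For
$k=1$ this removes the nearest neighbor assumption from the
convergence theorems of Andjel, Bramson \& Liggett (1988) and Ferrari
\& Fontes (1994) for the initial law $\mu_{\lambda,\rho}$.

\begin{corollary}
Consider the exclusion process with a finite range kernel satisfying
(A1) and $\bar p>0$. Let $0\le\lambda<\rho\le1$ with
$(\lambda,\rho)\neq(0,1)$. Then (\ref{cross}) holds with
\[
u^-=\lambda,\quad u^+=\rho,\quad s=\bar p\,(1-\lambda-\rho),\quad
D=\bar p\,\frac{\chi(\lambda)+\chi(\rho)}{\rho-\lambda}.
\]
In particular, if $\lambda+\rho=1$, then $\mu_{\lambda,\rho}S_1(t)$
converges to $\frac12\nu_\lambda+\frac12\nu_\rho$.
\end{corollary}

\noindent 2. Let $p(1)+p(-1)=1$, with $k$ arbitrary. A mark acts only
through its first direction and the largest distance it reaches
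before returning to its start. The generator is thus a positive
combination of totally asymmetric $i$-step generators, $i\le k$,
directed to the right or to the left. So (A2) holds by item 1, and
Theorem \ref{general} applies at every regular discontinuity.

\section*{References}
\begingroup\small\parindent0pt\parskip3pt

Andjel, E.D., Bramson, M. \& Liggett, T.M. (1988). Shocks in the
asymmetric exclusion process. {\sl Probab. Theory Related Fields}
{\bf 78}, 231--247.

Bahadoran, C., Guiol, H., Ravishankar, K. \& Saada, E. (2002). A
constructive approach to Euler hydrodynamics for attractive processes.
Application to $k$-step exclusion. {\sl Stochastic Process. Appl.}
{\bf 99}, 1--30.

Bahadoran, C., Guiol, H., Ravishankar, K. \& Saada, E. (2006). Euler
hydrodynamics of one-dimensional attractive particle systems. {\sl Ann.
Probab.} {\bf 34}, 1339--1369.

Bahadoran, C., Guiol, H., Ravishankar, K. \& Saada, E. (2010). Strong
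hydrodynamic limit for attractive particle systems on $\Z$.
{\sl Electron. J. Probab.} {\bf 15}, 1--43.

Barles, G. \& Souganidis, P.E. (1991). Convergence of approximation
schemes for fully nonlinear second order equations. {\sl Asymptotic
Anal.} {\bf 4}, 271--283.

Bramson, M. \& Mountford, T. (2002). Stationary blocking measures for
one-dimensional nonzero mean exclusion processes. {\sl Ann. Probab.}
{\bf 30}, 1082--1130.

De Masi, A., Kipnis, C., Presutti, E. \& Saada, E. (1989). Microscopic
structure at the shock in the asymmetric simple exclusion.
{\sl Stochastics Stochastics Rep.} {\bf 27}, 151--165.

Ferrari, P.A. \& Fontes, L.R.G. (1994). Shock fluctuations in the
asymmetric simple exclusion process. {\sl Probab. Theory Related
Fields} {\bf 99}, 305--319.

Ferrari, P.A., Fontes, L.R.G. \& Vares, M.E. (2000). The asymmetric
simple exclusion process with multiple shocks. {\sl Ann. Inst. H.
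Poincar\'e Probab. Statist.} {\bf 36}; arXiv:math/9911237.

Ferrari, P.A. \& Kipnis, C. (1995). Second class particles in the
rarefaction fan. {\sl Ann. Inst. H. Poincar\'e Probab. Statist.}
{\bf 31}, 143--154.

Gon\c calves, P. \& Jara, M. (2014). Nonlinear fluctuations of weakly
asymmetric interacting particle systems. {\sl Arch. Ration. Mech.
Anal.} {\bf 212}, 597--644.

Gon\c calves, P., Jara, M. \& Simon, M. (2017). Second order
Boltzmann--Gibbs principle for polynomial functions and applications.
{\sl J. Stat. Phys.} {\bf 166}, 90--113.

Guiol, H. (1999). Some properties of $k$-step exclusion processes.
{\sl J. Stat. Phys.} {\bf 94}, 495--511.

Guiol, H., Ravishankar, K. \& Saada, E. (1999). Hydrodynamics for
totally asymmetric $k$-step exclusion processes. arXiv:math/9911213.

Guiol, H., Ravishankar, K. \& Saada, E. (2003). Microscopic structure
of a decreasing shock for the asymmetric $k$-step exclusion process.
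{\sl Electron. Commun. Probab.} {\bf 8}, 170--178.

Kipnis, C. \& Landim, C. (1999). {\sl Scaling Limits of Interacting
Particle Systems}. Springer.

Liggett, T.M. (1975). Ergodic theorems for the asymmetric simple
exclusion process. {\sl Trans. Amer. Math. Soc.} {\bf 213}, 237--261.

Rezakhanlou, F. (1995). Microscopic structure of shocks in one
conservation laws. {\sl Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}
{\bf 12}, 119--153.

Wick, W.D. (1985). A dynamical phase transition in an infinite particle
system. {\sl J. Stat. Phys.} {\bf 38}, 1015--1025.

\endgroup
\end{document}
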